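# The exact $L^p\to L^q$ norms of the Radon transform on matrix spaces, and the Baernstein–Loss conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all exponents for which the Radon transform on $n\times m$ matrices maps $L^p$ to $L^q$. For each such pair with $p>1$ we find the exact norm and all extremizers. The case $m=1$ proves the 1997 conjecture of Baernstein and Loss on the norms of the $k$-plane transform. The endpoint case gives the sharp constant conjectured by Rubin for the Radon transform between Grassmannians. We also give an elementary almost everywhere inversion formula, valid for every $p$ for which the transform exists on $L^p$.

## 1. Introduction

Fix integers $m\ge1$ and $0<k<n$, and put $d=n-k$. Let $M_{n,m}$ be the space of real $n\times m$ matrices. Let $V=\{\xi\in M_{n,d}:\xi^\top\xi=I\}$, with its invariant *probability* measure $d\xi$. The Radon transform integrates over the matrix planes $\{x:\xi^\top x=t\}$, $t\in M_{d,m}$. It and its adjoint are
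$$Rf(\xi,t)=\int_{M_{k,m}}f(\xi t+\eta\omega)\,d\omega,\qquad R^*g(x)=\int_Vg(\xi,\xi^\top x)\,d\xi ,$$
where $[\xi\ \eta]\in O(n)$. For $m=1$, $R$ is the classical $k$-plane transform. Primes denote conjugate exponents, and we write
$$\|g\|_{s,q}=\Big(\int_V\|g(\xi,\cdot)\|_q^s\,d\xi\Big)^{1/s},\qquad \Delta(x)=\det(I+x^\top x)^{1/2},\qquad \Gamma_m(z)=\pi^{\frac{m(m-1)}4}\prod_{j=0}^{m-1}\Gamma\big(z-\tfrac j2\big).$$

### Previous results

**Existence and inversion.** Ournycheva and Rubin [OR1] proved that $Rf$ exists almost everywhere for all $f\in L^p$ exactly when
$$1\le p<p_0=\frac{n+m-1}{k+m-1}.$$
They showed that $R$ is injective exactly when $d\ge m$. In that case they recovered $f$ by a derivative in the sense of distributions followed by an $L^p$ limit. Pointwise inversion was posed as a problem in [OR2, §6]. Further formulas appear in [OR3], and an $L^2$ theory of inversion in [OOR].

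**Norms for $m=1$.** After work of Oberlin–Stein and Drury, Christ [C1] proved that $R:L^p\to L^q$ is bounded when $n/p'=d/q'$ and $q\le n+1$. Baernstein and Loss [BL] conjectured that $(1+|x|^2)^{-d/(2(p-1))}$ is an extremizer for every $1<q\le n+1$.

They proved this for $q=2$, using Lieb's sharp Hardy–Littlewood–Sobolev inequality, and for $k=2$ when $q$ is an integer or the functions are radial. The endpoint $q=n+1$ was settled by Christ [C2], Drouot [Dro] and Flock [F1]. The general case is recorded as open in [F2]. For $k=1$, $q=2$, an affine-invariant strengthening is contained in Haddad–Ludwig [HL].

**Norms for $m>1$.** Boundedness at the endpoint is equivalent to an estimate of Drury [Dru] on Grassmannians, with an unspecified constant. Rubin [R1, Conjecture 2.4 and §3] conjectured the sharp constant. To my knowledge it was known only in the cases that reduce, directly or by duality, to $m=1$.

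### New results

For a real number $\nu\ge m$, put
$$N=n+\nu,\qquad p=\frac N{k+\nu},\qquad q=\frac N\nu,\qquad s=\frac Nm. \tag{1}$$
Thus $p'=N/d$, $q'=N/n$, $s'=N/(N-m)$, and $s\ge q$.

**Theorem 1.** *For every $\nu\ge m$ and $f\in L^p(M_{n,m})$,*
$$\|Rf\|_{s,q}\le\Omega\,\|f\|_p,\qquad \Omega=\left(\frac{\Gamma_m(\nu/2)^{d}\,\Gamma_m(N/2)^{k}}{\Gamma_m((k+\nu)/2)^{n}}\right)^{1/N}. \tag{2}$$
*Equality holds if and only if*
$$f(x)=c\,\det\big(b+(x-x_0)^\top a\,(x-x_0)\big)^{-(k+\nu)/2} \tag{3}$$
*with $c\in\mathbb C$, $x_0\in M_{n,m}$, and positive definite $a\in M_{n,n}$, $b\in M_{m,m}$.*

**Corollary 2.** *Let $1\le p,q\le\infty$. Then $R:L^p(M_{n,m})\to L^q(V\times M_{d,m})$ is bounded if and only if $p=q=1$ or $(p,q)$ is given by (1) for some $\nu\ge m$. In the latter case the norm is $\Omega$. The extremizers are all the nonzero functions (3) if $\nu=m$, and those with $a$ scalar if $\nu>m$.*

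Since $d/(p-1)=k+\nu$, the case $m=1$ proves the Baernstein–Loss conjecture stated above for all $n,k,q$. We do not address their separate conjecture on rearrangements.

Let $G_i(\mathbb R^M)$ be the Grassmannian with its invariant probability measure. For $i<l$ and $B\in G_l(\mathbb R^M)$, let $\mathcal F\varphi(B)$ be the mean of $\varphi$ over $G_i(B)$.

**Corollary 3.** *For $0<i<l<M$,*
$$\|\mathcal F\varphi\|_{L^{M/i}(G_l(\mathbb R^M))}\le\|\varphi\|_{L^{M/l}(G_i(\mathbb R^M))}.$$
*Equality holds if and only if $\varphi(E)=c\det(P|_E)^{-l/2}$ for a positive definite quadratic form $P$ on $\mathbb R^M$.*

This is the inequality conjectured in [R1].

For the last result, let $D=\det\big(\tfrac{1+\delta_{ij}}2\,\partial/\partial a_{ij}\big)$ act on functions of a symmetric $m\times m$ matrix $a$.

**Theorem 4.** *Let $d\ge m$, and fix an integer $\ell>nm/2$. Put*
$$w(t)=c_\ell\,D^\ell\Big[\det(a)^{k/2}\det(a+t^\top t)^{-n/2}\Big]_{a=I},$$
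*with the constant $c_\ell$ given in §7. If $f\Delta^{-d}\in L^1(M_{n,m})$, then at every Lebesgue point of $f$,*
$$f(x)=\lim_{\varepsilon\to0^+}\varepsilon^{-nm}\int_V\int_{M_{d,m}}Rf(\xi,t)\,w\Big(\frac{t-\xi^\top x}{\varepsilon}\Big)\,dt\,d\xi ,\tag{4}$$
*and the integrals converge absolutely. This applies to all $f\in L^p$ with $1\le p<p_0$, and then the limit also holds in $L^p$.*

### Method

The proof of Theorem 1 uses no symmetrization. We normalize a centre of mass and sum the second variation over coordinate functions. This is the idea of Frank and Lieb [FL], which goes back to Hersch.

The new ingredients are the two identities of §3. For the mixed norm in (2), the summed second variation is exactly minus a sum of squares. Its vanishing forces a first-order differential equation, whose solutions give (3). We work with near-extremizers, so we need no existence or regularity theory for extremizers. The only earlier norm estimate used is Christ's endpoint bound for $m=1$, without its sharp constant.

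The exponents are those of (1) unless stated otherwise. On matrices, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ denote the Hilbert–Schmidt product and norm.

## 2. Preliminaries

### The model function

By [OR1, (A.6)], for $\lambda>l+m-1$,
$$Z_{l,m}(\lambda):=\int_{M_{l,m}}\Delta^{-\lambda}=\pi^{lm/2}\,\frac{\Gamma_m((\lambda-l)/2)}{\Gamma_m(\lambda/2)} .\tag{5}$$
If $x=\xi t+\eta\omega(I+t^\top t)^{1/2}$, then $\Delta(x)=\Delta(t)\Delta(\omega)$. Hence $f_0=\Delta^{-(k+\nu)}$ satisfies
$$Rf_0(\xi,t)=Z_{k,m}(k+\nu)\,\Delta(t)^{-\nu}.$$
Since $Z_{n,m}(N)=Z_{d,m}(N)Z_{k,m}(k+\nu)$, we obtain
$$\frac{\|Rf_0\|_{s,q}}{\|f_0\|_p}=Z_{n,m}(N)^{d/N}Z_{d,m}(N)^{-n/N}=\Omega .\tag{6}$$

### Affine invariance

For $\alpha\in GL(n)$, put $\delta_\alpha(\xi)=\det(\xi^\top\alpha\alpha^\top\xi)^{1/2}$. The tangent space of $G_d(\mathbb R^n)$ at $\theta=\operatorname{span}\xi$ is $\operatorname{Hom}(\theta,\mathbb R^n/\theta)$. So the map $\theta\mapsto\alpha^\top\theta$ has Jacobian $\delta_\alpha^{-k}(|\det\alpha|/\delta_\alpha)^d$. This gives the formula of Furstenberg and Tzkoni:
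$$\int_VH(\operatorname{span}\alpha^\top\xi)\,\delta_\alpha(\xi)^{-n}d\xi=|\det\alpha|^{-d}\int_VH(\operatorname{span}\xi)\,d\xi .\tag{7}$$

The function $Rf(\xi,\cdot)$ is the density of the image of $f\,dx$ under $x\mapsto\xi^\top x$. Therefore $f_\alpha(x)=|\det\alpha|^{-m}f(\alpha^{-1}x)$ satisfies
$$\|f_\alpha\|_p=|\det\alpha|^{-m/p'}\|f\|_p,\qquad\|Rf_\alpha(\xi,\cdot)\|_q=\delta_\alpha(\xi)^{-m/q'}\|Rf(\tilde\xi,\cdot)\|_q,\tag{8}$$
where $\tilde\xi\in V$ has the same span as $\alpha^\top\xi$.

Since $sm/q'=n$ and $d/s=m/p'$, formulas (7) and (8) show that $f$ and $f_\alpha$ have the same ratio $\|Rf\|_{s,q}/\|f\|_p$. Translations also preserve this ratio. So does $x\mapsto x\beta$ for $\beta\in GL(m)$, because $n/p'=d/q'$. Thus the ratio is invariant under the group $\mathcal G$ of invertible matrices
$$T=\begin{pmatrix}\alpha&\gamma\\0&\beta\end{pmatrix},\qquad\text{acting by}\quad T\cdot x=(\alpha x+\gamma)\beta^{-1}.$$

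### Balancing

Let $E_x\subset\mathbb R^{n+m}$ be the column span of $\binom{x}{I_m}$, and let $A(x)$ be the orthogonal projection onto $E_x$. Call $f\ge0$ *balanced* if $\|f\|_p=1$ and
$$\int A(x)f(x)^p\,dx=A^0:=\frac1N\begin{pmatrix}mI_n&0\\0&\nu I_m\end{pmatrix}.$$
For $m=1$, this is the likelihood equation for Student's distribution; compare [KT].

**Lemma 5.** *For every nonzero $f\ge0$ in $L^p$, some function $c\,f(T^{-1}\cdot x)$ with $c>0$ and $T\in\mathcal G$ is balanced.*

*Proof.* Assume $\|f\|_p=1$. Let $J_T(x)$ be the factor by which $T$ multiplies $m$-dimensional volume on $E_x$, and set
$$F(T)=N\int f^p\log J_T\,dx-m\log|\det T|-(\nu-m)\log|\det\beta| .$$
This function is continuous and is unchanged when $T$ is multiplied by a scalar. We may therefore assume that $T$ has singular values $1=\sigma_1\ge\dots\ge\sigma_{n+m}=1/\kappa$. We claim that $F(T)\to\infty$ as $\kappa\to\infty$.

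Put $\sigma=\sigma_1\cdots\sigma_m$, and let the columns of $v$ be the first $m$ right singular vectors of $T$. Then $|\det\beta|\le\sigma$, and the Cauchy–Binet formula gives
$$\max\Big(\kappa^{-m},\ \Delta(x)^{-1}\big|\det\big(v^\top\tbinom xI\big)\big|\Big)\le J_T(x)/\sigma\le1 .$$
Along any sequence with $\kappa\to\infty$, pass to a subsequence on which $v\to v_\infty$. The polynomial $\det(v_\infty^\top\binom xI)$ is not identically zero, because the spaces $E_x$ are dense in the Grassmannian. So it is nonzero almost everywhere. Bounded convergence gives $\int f^p\log(J_T/\sigma)=o(\log\kappa)$. Hence
$$\begin{aligned}F(T)&\ge(n+m)\log\sigma-m\log|\det T|-o(\log\kappa)\\&=\sum_{i\le m<j}\log\frac{\sigma_i}{\sigma_j}-o(\log\kappa)\ \ge\ (1-o(1))\log\kappa .\end{aligned}$$
This proves the claim, so $F$ has a minimizer $T$.

We have $J_{UT}(x)=J_U(T\cdot x)J_T(x)$ and $\frac{d}{d\tau}\big|_{\tau=0}\log J_{I+\tau H}(x)=\operatorname{tr}(HA(x))$. Put $\bar A=\int A(T\cdot x)f^p\,dx$. Differentiating $F((I+\tau H)T)$ gives $\operatorname{tr}(H\bar A)=\operatorname{tr}(HA^0)$ for every block upper triangular $H$. Since $\bar A$ is symmetric, $\bar A=A^0$. The map $x\mapsto T\cdot x$ has constant Jacobian, so the lemma follows. ∎

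## 3. Two identities

Let $C(\xi,t)$ be the orthogonal projection of $\mathbb R^{n+m}$ onto the column span of $\binom{\xi}{-t^\top}$. When $t=\xi^\top x$,
$$AC=0,\qquad|A|^2=m,\qquad|C|^2=d .\tag{9}$$
With $S=I_n+xx^\top$, the upper left $n\times n$ blocks of $A$ and $C$ are then, respectively,
$$I-S^{-1}\qquad\text{and}\qquad K:=\xi(I+tt^\top)^{-1}\xi^\top=\xi(\xi^\top S\xi)^{-1}\xi^\top .\tag{10}$$

Let $\mu$ be any probability measure on $M_{n,m}\times V$, and regard $x$, $\xi$ and $t=\xi^\top x$ as random variables. For bounded real functions $\phi(x)$ and $\psi(\xi,t)$, define
$$Q_\mu(\phi,\psi)=p\operatorname{Var}\phi+q'\,\mathbb E\operatorname{Var}(\psi\mid\xi)+s'\operatorname{Var}\mathbb E(\psi\mid\xi)-\operatorname{Var}(\phi+\psi).$$
This will be the second variation. Our test functions are the entries of
$$\Phi=(N-d)A,\qquad\Psi=-nC .$$
We also put
$$C^0_\xi=\frac1N\begin{pmatrix}(N-m)\,\xi\xi^\top&0\\0&dI_m\end{pmatrix},\qquad C^0=\int_VC^0_\xi\,d\xi=\frac dn(I-A^0),$$
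$$\kappa_1=n^2(q'-s')=\frac{nN(\nu-m)}{N-m},\qquad\kappa_2=n^2(s'-1)=\frac{mn^2}{N-m}.$$
Then $\kappa_2>0$ and $\kappa_1+\kappa_2=n\nu$. The hypothesis $\nu\ge m$ says exactly that $\kappa_1\ge0$.

**Lemma 6.** *For every $\mu$,*
$$\sum_{a,b=1}^{n+m}Q_\mu(\Phi_{ab},\Psi_{ab})=-\kappa_1\,\mathbb E\big|\mathbb E(C\mid\xi)-C^0_\xi\big|^2-\kappa_2\,|\mathbb EC-C^0|^2+O\big(|\mathbb EA-A^0|\big),$$
*where the implied constant does not depend on $\mu$.*

*Proof.* Write $C_\xi=\mathbb E(C\mid\xi)$. Expanding the variances and using (9), we find that the sum equals
$$d(N-d)\big(m-|\mathbb EA|^2\big)+n\nu d-\kappa_1\mathbb E|C_\xi|^2-\kappa_2|\mathbb EC|^2-2n(N-d)\langle\mathbb EA,\mathbb EC\rangle .$$
Let $\Sigma$ be this expression with $\mathbb EA$ replaced by $A^0$. The replacement costs $O(|\mathbb EA-A^0|)$. Put
$$G_\xi=\kappa_1C^0_\xi+\kappa_2C^0+n(N-d)A^0 .$$
On $\operatorname{span}\xi\oplus0$, this matrix acts as the scalar
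$$n(\nu-m)+\frac{mnd}N+\frac{mn(N-d)}N=n\nu .$$
On $0\oplus\mathbb R^m$, it acts as the scalar
$$\frac{(\kappa_1+\kappa_2)d}N+\frac{n\nu(N-d)}N=n\nu .$$
Both $C_\xi$ and $C^0_\xi$ have trace $d$ and range contained in $\operatorname{span}\xi\oplus\mathbb R^m$. Therefore
$$\langle G_\xi,C_\xi\rangle=\langle G_\xi,C^0_\xi\rangle=n\nu d .\tag{11}$$

Note that $|C^0_\xi|$ is independent of $\xi$ and that $\langle C^0,C^0_\xi\rangle=|C^0|^2$. Using (11) first for $C_\xi$ and then for $C_\xi^0$, we get
$$\begin{aligned}
\Sigma+\kappa_1\mathbb E|C_\xi-C^0_\xi|^2&+\kappa_2|\mathbb EC-C^0|^2\\
&=d(N-d)(m-|A^0|^2)-n\nu d+\kappa_1|C^0_\xi|^2+\kappa_2|C^0|^2\\
&=d(N-d)(m-|A^0|^2)-n(N-d)\langle A^0,C^0\rangle\\
&=(N-d)\,\langle A^0,\ dI-dA^0-nC^0\rangle=0 .
\end{aligned}$$
The last line uses $\operatorname{tr}A^0=m$. ∎

For a scalar function $u$ on $M_{n,m}$, let $\nabla u=(\partial u/\partial x_{ir})$. For an $n\times n$ matrix function $F$, let $(\operatorname{div}F)_{ir}=\sum_j\partial F_{ij}/\partial x_{jr}$. Both are $n\times m$ matrices.

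**Lemma 7.** *Let $g\ge0$, and suppose that $u=R^*g$ is locally integrable. Put*
$$Y=R^*(gK)-\tfrac dn\,u\,S^{-1}.$$
*Then, in the sense of distributions,*
$$\nabla(\Delta^du)=\Delta^d\Big(\frac nk\operatorname{div}(YS)-nYx\Big).$$

*Proof.* Fix $\xi$ and put $\Pi=I-KS$. By (10), we have $\Pi\xi=0$, $K\Pi^\top=0$ and $\operatorname{tr}\Pi=k$.

For any first-order derivative $\partial$ in $x$, we have $\partial K=-K(\partial S)K$, and so $\partial\Pi=-K(\partial S)\Pi$. If $x_r$ is the $r$-th column of $x$, then $\partial S/\partial x_{jr}=e_jx_r^\top+x_re_j^\top$. Hence
$$\operatorname{div}\Pi=-K\Pi^\top x-(\operatorname{tr}\Pi)Kx=-kKx .$$
For almost every $\xi$, the function $h(x)=g(\xi,\xi^\top x)$ is locally integrable. The columns of its distributional gradient lie in $\operatorname{span}\xi$, so $\Pi\nabla h=0$. Thus $\operatorname{div}(h\Pi)=-khKx$. Integrating in $\xi$ gives
$$\frac kn\nabla u-\operatorname{div}(YS)=-k\Big(\frac dn\,uS^{-1}x+Yx\Big).$$
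Since $\nabla\log\Delta=S^{-1}x$, this is the claim. ∎

## 4. Near-extremizers

We use the Nečas inequality. For a ball $U$, $1<r<\infty$, and $w\in L^r(U)$ with mean $w_U$, it states that
$$\|w-w_U\|_{L^r(U)}\le c\,\|\nabla w\|_{W^{-1,r}(U)} .\tag{12}$$
This is dual to Bogovskii's solution of the divergence equation [G, Theorem III.3.1].

Let $\Lambda=\sup_{f\ne0}\|Rf\|_{s,q}/\|f\|_p$.

**Proposition 8.** *Suppose $\Lambda<\infty$. Let $f_j$ be balanced, with $\Lambda_j:=\|Rf_j\|_{s,q}\to\Lambda$. Then a subsequence of $f_j^p$ converges in $L^1_{\rm loc}$ to $c\,\Delta^{-N}$ for some $c\ge0$.*

*Proof.* Choose $g_j\ge0$ with $\|g_j\|_{s',q'}=1$ and $\iint g_jRf_j=\Lambda_j$. We omit the index $j$ on functions and measures, and $o(1)$ refers to $j\to\infty$. Define the probability measures
$$d\mu=\Lambda_j^{-1}f(x)\,g(\xi,\xi^\top x)\,dx\,d\xi,\qquad d\rho=g(\xi,t)^{q'}\,\|g(\xi,\cdot)\|_{q'}^{s'-q'}\,dt\,d\xi .$$

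**Step 1: first and second variations.** Let $\phi(x)$ and $\psi(\xi,t)$ be real Borel functions bounded in absolute value by $N$. Consider
$$h(\tau)=\log\frac{\Lambda\,\|fe^{\tau\phi}\|_p\,\|ge^{\tau\psi}\|_{s',q'}}{\iint ge^{\tau\psi}R(fe^{\tau\phi})}\ \ge\ 0 .$$
With $\epsilon=\log(\Lambda/\Lambda_j)=o(1)$, we have
$$h(\tau)=\epsilon+\frac1p\log\int e^{p\tau\phi}f^p+\frac1{s'}\log\mathbb E_\rho\Big[\mathbb E_\rho(e^{q'\tau\psi}\mid\xi)^{s'/q'}\Big]-\log\mathbb E_\mu e^{\tau(\phi+\psi)} .$$
The derivatives of $h$ are built by sums, products and expectations (possibly conditional) from $\phi$ and $\psi$, under tilted probability measures. So $h''$ and $h'''$ are bounded uniformly in $\tau,j,\phi,\psi$. Taylor's formula gives
$$0\le\epsilon+h'(0)\tau+c\tau^2,\qquad0\le h(\tau)+h(-\tau)\le2\epsilon+h''(0)\tau^2+c|\tau|^3 .$$
Hence $h'(0)=o(1)$ and $h''(0)\ge-o(1)$, uniformly in $\phi$ and $\psi$. Explicitly,
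$$h'(0)=\int\phi f^p+\mathbb E_\rho\psi-\mathbb E_\mu(\phi+\psi),$$
$$h''(0)=p\operatorname{Var}_{f^p}\phi+q'\,\mathbb E_\rho\operatorname{Var}_\rho(\psi\mid\xi)+s'\operatorname{Var}_\rho\mathbb E_\rho(\psi\mid\xi)-\operatorname{Var}_\mu(\phi+\psi).$$

The first formula shows that the $\mu$-laws of $x$ and of $(\xi,t)$ are within $o(1)$ of $f^pdx$ and of $\rho$ in total variation. In particular,
$$\mathbb E_\mu A=A^0+o(1).\tag{13}$$

Variances of uniformly bounded functions are Lipschitz in the measure with respect to total variation. The same is true of
$$\mathbb E\operatorname{Var}(\psi\mid\xi)=\inf_{|b|\le N}\mathbb E\big(\psi-b(\xi)\big)^2,$$
and therefore of $\operatorname{Var}\mathbb E(\psi\mid\xi)=\operatorname{Var}\psi-\mathbb E\operatorname{Var}(\psi\mid\xi)$. So $h''(0)=Q_\mu(\phi,\psi)+o(1)$, and
$$Q_\mu(\phi,\psi)\ge-o(1)\qquad\text{uniformly for }|\phi|,|\psi|\le N .\tag{14}$$

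**Step 2: the test functions are almost null vectors.** By (14), each term $Q_\mu(\Phi_{ab},\Psi_{ab})$ is at least $-o(1)$. By Lemma 6 and (13), their sum is at most $-\kappa_2|\mathbb E_\mu C-C^0|^2+o(1)$. Hence
$$Q_\mu(\Phi_{ab},\Psi_{ab})=o(1)\ \text{ for all }a,b,\qquad\mathbb E_\mu C=C^0+o(1).\tag{15}$$

Let $|\chi(x)|\le1$ and $|\tau|\le1$. Since $(p-1)\Phi-\Psi=dA+nC$, we have
$$Q_\mu(\Phi_{ab}+\tau\chi,\Psi_{ab})=Q_\mu(\Phi_{ab},\Psi_{ab})+2\tau\operatorname{Cov}_\mu\big(\chi,(dA+nC)_{ab}\big)+(p-1)\tau^2\operatorname{Var}_\mu\chi .$$
Apply (14) and (15) with both signs of $\tau$. Letting $j\to\infty$ and then $\tau\to0$ shows that the covariance is $o(1)$, uniformly in $\chi$.

By (13) and (15), $\mathbb E_\mu(dA+nC)=dI+o(1)$. Therefore
$$\sup_{|\chi|\le1}\big|\mathbb E_\mu\big[\chi(x)\,(dA+nC-dI)\big]\big|=o(1).$$
By (10), the upper left block of $dA+nC-dI$ is $nK-dS^{-1}$. With $u$ and $Y$ as in Lemma 7, taking $\chi=\operatorname{sign}Y_{ab}$ for each entry gives
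$$\int f\,|Y|\,dx=o(1).\tag{16}$$

**Step 3: rigidity.** We have $\|u\|_{p'}\le\Lambda$, $\|f^{p-1}\|_{p'}=1$, and $\int f\,(u/\Lambda+f^{p-1})\to2$. By uniform convexity of $L^{p'}$,
$$e:=u-\Lambda f^{p-1}\to0\quad\text{in }L^{p'} .\tag{17}$$
The matrices $K$ and $S^{-1}$ are bounded, so $|Y|\le cu$. Thus
$$|Y|^{p'}\le c\,\big(f+|e|^{p'-1}\big)\,|Y| .$$
Now (16), (17) and Hölder's inequality give $\|Y\|_{p'}\to0$.

By Lemma 7, $\nabla(\Delta^du)\to0$ in $W^{-1,p'}(U)$ for every ball $U$. Pass to a subsequence on which the means of $\Delta^du$ over the unit ball converge. By (12), applied on larger and larger balls, $\Delta^du$ converges to a constant in $L^{p'}_{\rm loc}$. By (17), $f^{p-1}$ converges in $L^{p'}_{\rm loc}$ to a multiple of $\Delta^{-d}$. Raising to the power $p'=N/d$ finishes the proof. ∎

## 5. Proof of Theorem 1

### The inequality for $m=1$

Christ [C1] proved that $R$ is bounded from $L^{p_1}(\mathbb R^n)$ to $L^{n+1}(V\times\mathbb R^d)$, where $p_1=(n+1)/(k+1)$.

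Let $f\ge0$ with $\|f\|_p=1$, and put $\vartheta=(n+1)/N$. Hölder's inequality gives $Rf\le R(f^p)^{1-\vartheta}R(f^{p/p_1})^{\vartheta}$. Since $R(f^p)(\xi,\cdot)$ has integral $1$, a second use of Hölder's inequality gives
$$\|Rf(\xi,\cdot)\|_q^N\le\|R(f^{p/p_1})(\xi,\cdot)\|_{n+1}^{n+1}.$$
Integrating in $\xi$ shows that $\Lambda<\infty$.

Take a nonnegative maximizing sequence $f_j$. By Lemma 5 and affine invariance, we may assume that it is balanced. By Proposition 8, we may also assume that $f_j^p\to c\Delta^{-N}$ in $L^1_{\rm loc}$.

For $m=1$, the lower right entry of $A(x)$ is $\Delta(x)^{-2}=(1+|x|^2)^{-1}$, which vanishes at infinity. So the balancing condition passes to the limit:
$$\frac\nu N=\lim_j\int f_j^p\,\Delta^{-2}=c\,Z_{n,1}(N+2)=\frac\nu N\,c\,Z_{n,1}(N).$$
Thus $c\Delta^{-N}$ has integral $1$, and the convergence holds in $L^1(\mathbb R^n)$. Since $|y-z|^p\le|y^p-z^p|$ for $y,z\ge0$, the sequence $f_j$ converges in $L^p$ to a nonzero multiple of $f_0$. By (6), $\Lambda=\Omega$.

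### The inequality for all $m$

Put $\mathcal K_{m,\nu}=Z_{n,m}(N)Z_{d,m}(N)^{-n/d}$. By duality and (6), inequality (2) is equivalent to
$$\int(R^*g)^{N/d}dx\le\mathcal K_{m,\nu}\bigg(\int_V\Big(\int g^{N/n}dt\Big)^{\frac n{N-m}}d\xi\bigg)^{\frac{N-m}d}\qquad(g\ge0).\tag{18}$$

We prove (18) by induction on $m$. Let $m\ge2$, and split off the last column by writing $x=[y\ z]$ and $t=[\tau\ v]$. Define
$$G(\xi,\tau)=\Big(\int_{\mathbb R^d}g(\xi,[\tau\ v])^{N/n}dv\Big)^{n/(N-1)} .$$
For fixed $y$, apply the case $(1,\nu)$ of (18) to $(\xi,v)\mapsto g(\xi,[\xi^\top y\ \ v])$. This gives
$$\int_{\mathbb R^n}R^*g([y\ z])^{N/d}dz\le\mathcal K_{1,\nu}\,\big(R^*G(y)\big)^{(N-1)/d}.$$
Now integrate in $y$ and apply the case $(m-1,\nu-1)$ to $G$. Since $\int G^{(N-1)/n}d\tau=\int g^{N/n}dt$, we obtain (18) with constant $\mathcal K_{1,\nu}\mathcal K_{m-1,\nu-1}$.

By (5), $Z_{l,m}(N)=Z_{l,1}(N)Z_{l,m-1}(N-1)$, so this constant equals $\mathcal K_{m,\nu}$. Together with (6), this shows that $\Lambda=\Omega$ for every $m$.

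### Equality

The functions (3) are the constant multiples of the $\mathcal G$-translates of $f_0$, so they give equality.

Conversely, let $f\ne0$ give equality. Then so does $|f|$. Balance $|f|$ by Lemma 5, and apply Proposition 8 to the constant sequence. This shows that $|f|$ has the form (3).

Moreover $|Rf|=R|f|$ almost everywhere, so $f/|f|$ is essentially constant on almost every plane. Hence, for almost every $\xi$, it is invariant under translations by $\{y:\xi^\top y=0\}$. These subspaces span $M_{n,m}$, so $f/|f|$ is constant. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** The case $p=q=1$ is Fubini's theorem. For the exponents (1), we have $\|Rf\|_{q,q}\le\|Rf\|_{s,q}$, with equality for $f_0$. So the norm is $\Omega$.

If $\nu=m$, then $s=q$ and the extremizers are those of Theorem 1. If $\nu>m$, then $s>q$, and equality also requires $\|Rf(\xi,\cdot)\|_q$ to be constant in $\xi$. For the function (3), formula (8) shows that this norm is proportional to $\det(\xi^\top a^{-1}\xi)^{-m/(2q')}$. Since $0<d<n$, it is constant exactly when $a$ is scalar.

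Conversely, suppose that $R:L^p\to L^q$ is bounded. Dilations force $n/p'=d/q'$. It remains to show that $q\le(n+m)/m$.

Apply (8), which holds for all exponents, to $f=e^{-|x|^2}$. It shows that $\delta_\alpha^{-m/q'}$ is bounded in $L^q(V)$, uniformly for $\det\alpha=1$. If $q>(n+m)/m$, it follows that the probability densities $\delta_\alpha^{-n}$ are uniformly bounded in $L^r(G_d(\mathbb R^n))$ for some $r>1$.

By (7), $\delta_\alpha^{-n}$ is the density of $\alpha^{-\top}\theta$ when $\theta$ is uniform. These laws converge to a point mass for $\alpha=\operatorname{diag}(\lambda^{-k}I_d,\lambda^dI_k)$ as $\lambda\to\infty$. This is a contradiction. ∎

**Proof of Corollary 3.** Take $m=\nu=i$, $n=M-i$ and $k=l-i$. Then $N=M$, $p=M/l$ and $q=s=M/i$. Put $B(\xi,t)=\ker C(\xi,t)$. We use two descriptions of invariant measures.

First, if $x\in M_{n,m}$ has density proportional to $\Delta^{-(n+m)}=f_0^p$, then $E_x$ is uniform. This is the standard formula for the invariant measure in graph coordinates.

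Second, if $(\xi,t)$ has density proportional to $\Delta(t)^{-(n+m)}$, and hence to $(Rf_0)^q$, then $B(\xi,t)$ is uniform. To see this, take a standard Gaussian $(n+m)\times d$ matrix, whose span is uniform, and write it as $\binom{\xi}{-t^\top}r^{1/2}$ with $r$ positive definite. In polar coordinates, the density of $(\xi,t)$ is proportional to
$$\int_{r>0}\det(r)^{(n+m-d-1)/2}e^{-\operatorname{tr}(r(I+tt^\top))/2}\,dr=c\,\Delta(t)^{-(n+m)} .$$

The columns of $\binom\eta0$ and $\binom{\xi t}{I}(I+t^\top t)^{-1/2}$ form an orthonormal basis of $B(\xi,t)$. If $x=\xi t+\eta\omega(I+t^\top t)^{1/2}$, then in this basis $E_x$ is the span of $\binom\omega I$, and $f_0(x)=\Delta(t)^{-(k+m)}\Delta(\omega)^{-(k+m)}$.

Put $f(x)=\varphi(E_x)f_0(x)$. The first description, applied inside $B(\xi,t)$, gives
$$Rf(\xi,t)=\mathcal F\varphi(B(\xi,t))\,Rf_0(\xi,t).$$
Therefore $\|Rf\|_{q,q}/\|f\|_p=\Omega\,\|\mathcal F\varphi\|_q/\|\varphi\|_p$, and Theorem 1 applies. Completing the square shows that the matrices inside the determinant in (3) are exactly those of the form $\binom xI^{\!\top}P\binom xI$ with $P$ positive definite. This gives the equality cases. ∎

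## 7. Proof of Theorem 4

The argument is a matrix analogue of the approximate inversion method of Samko and Rubin; see [R2].

Taking $H=1$ and $\alpha=S^{1/2}$ in (7) gives
$$R^*(\Delta^{-n})=\Delta^{-d}.\tag{19}$$
For positive definite $a$, put $g_a(t)=\det(a)^{k/2}\det(a+t^\top t)^{-n/2}$. Replacing $x$ by $xa^{-1/2}$ in (19), we get
$$R^*g_a(x)=\det(a+x^\top x)^{-d/2}.$$

Cayley's identity [OR1, §1.4] states that
$$D\det(a)^{-\beta}=(-1)^m\frac{\Gamma_m(\beta+1)}{\Gamma_m(\beta)}\det(a)^{-\beta-1}\qquad\big(\beta>\tfrac{m-1}2\big).$$
It applies for all $\beta\ge d/2$ because $d\ge m$. Define
$$c_\ell=\frac{(-1)^{m\ell}\,\Gamma_m(d/2)}{\Gamma_m(d/2+\ell)\,Z_{n,m}(d+2\ell)} .$$
Here $Z_{n,m}(d+2\ell)$ is finite since $2\ell>nm\ge n+m-1$. Differentiating under the integral over the compact manifold $V$ gives
$$R^*w=W:=\Delta^{-d-2\ell}/Z_{n,m}(d+2\ell),$$
which is a probability density.

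Every $a$-derivative of $g_a$ is $g_a$ times a polynomial in the entries of $a^{-1}$ and $(a+t^\top t)^{-1}$. At $a=I$ these entries are bounded, so $|w|\le c\Delta^{-n}$. By (19), $R^*|w|\le c\Delta^{-d}$.

For fixed $x$ and $\varepsilon$, the functions $\Delta((z-x)/\varepsilon)$ and $\Delta(z)$ are comparable uniformly in $z$, because the corresponding quadratic forms are comparable. By Tonelli's theorem, the integral in (4) converges absolutely. By Fubini's theorem, the expression under the limit equals $f*W_\varepsilon(x)$, where $W_\varepsilon(z)=\varepsilon^{-nm}W(z/\varepsilon)$.

Since $\Delta(z)^2\ge1+|z|^2$, for $\varepsilon\le1$ we have
$$W_\varepsilon(z)\le c\,\varepsilon^{-nm}\big(1+|z|^2/\varepsilon^2\big)^{-\ell}\,\Delta(z)^{-d}.$$
So the part of $f$ outside the unit ball about $x$ contributes $O(\varepsilon^{2\ell-nm})$, which tends to $0$. The remaining part is integrable, and $W$ has an integrable radially decreasing majorant. Its contribution therefore tends to $f(x)$ whenever $x$ is a Lebesgue point.

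Finally, if $1\le p<p_0$, then $dp'>n+m-1$. So $\Delta^{-d}\in L^{p'}$ by (5), and $f\Delta^{-d}\in L^1$ for every $f\in L^p$. Convergence in $L^p$ holds because $W_\varepsilon$ is an approximate identity. ∎
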